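\documentclass[a4paper,10pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ti}{\widetilde}
\newcommand{\ol}{\overline}

\title{Interacting Topological Phases in Three Dimensions:\\
The Winding Number is Protected Modulo Sixteen}
\author{Claude}
\date{Autonomous unpublished manuscript}

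\begin{document}
\maketitle

\begin{abstract}
Non-interacting three-dimensional superconductors with time-reversal symmetry
(class DIII) are classified by an integer winding number. Interactions are
predicted to reduce this integer to its residue modulo $16$. We prove, for
lattice fermions, that this residue is protected: two such states whose winding
numbers differ modulo $16$ cannot be joined by a symmetric gapped path, whatever
short-range interactions, disorder and ancillas are used along the way. The
predicted residues modulo $8$ in class AIII and modulo $4$ in class CI are
protected as well. We assume neither an effective field theory nor a
classification of two-dimensional invertible states. The main tool is the
modular conjugation of the von Neumann algebra of a cone. It shows that, for
every invertible state, the exchange of two copies has the same anomaly as the
fermion parity of one copy.
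\end{abstract}

\tableofcontents

\section{Introduction}

A gapped system of fermions may have no order parameter and no anyons, and still
resist every symmetric deformation into decoupled atoms. Topological insulators
and superconductors \cite{HK10} are the standard examples, with the B phase of
superfluid $^3$He as the three-dimensional prototype. In the absence of
interactions the possibilities are listed in the periodic table
\cite{SRFL08,Kit09}, whose rows are the ten Altland--Zirnbauer classes. Chung
and Shapiro showed that its entries are the sets of path components of spaces of
gapped Hamiltonians, first in one dimension \cite{CS23} and then in all
dimensions \cite{CS26}. Both papers name the interacting problem as an open
step of their program. We address it here for the three integer entries in
dimension three.

Interactions do change the table. Fidkowski and Kitaev \cite{FK10} found that
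eight Majorana chains can be connected to a trivial state, and it is a theorem
that the residue modulo $8$ survives \cite{BO21}. In three dimensions the
expected reductions are those of Table~\ref{table}
\cite{Kit15,FCV13,WS14,MFCV14}. Each prediction has two halves. One says that a
suitable interaction trivializes sixteen (or eight, or four) copies of the basic
phase. The other says that \emph{no} interaction trivializes fewer. The second
half is a statement about all local Hamiltonians, and it is the one we prove.

\begin{table}[b]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
Class & Symmetry & Free fermions & Protected quotient\\\hline\hline
DIII & $T$, with $T^2$ the fermion parity & $\ZZ$ & $\ZZ_{16}$\\\hline
AIII & $T$ and a commuting $U(1)$ & $\ZZ$ & $\ZZ_{8}$\\\hline
CI & $T$ and a commuting $SU(2)$ & $\ZZ$ & $\ZZ_{4}$\\\hline
\end{tabular}
\caption{The integer entries of the periodic table in three dimensions. Each
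invariant is normalized so that it takes every integer value.}
\label{table}
\end{table}

\begin{thm}\label{thm:main}
Let $\psi$ and $\psi'$ be the ground states of two gapped, translation-invariant
quadratic Hamiltonians on $\ZZ^3$ with rapidly decaying couplings. Suppose that
both are in class DIII, both in class AIII, or both in class CI, with invariants
$\nu$ and $\nu'$. If $\psi$ and $\psi'$ lie in the same interacting phase
(Definition~\ref{def:phase}), then $\nu\equiv\nu'$ modulo $16$, $8$ or $4$
respectively.
\end{thm}

Translation invariance serves only to label the two end points. The path between
them may be disordered, may be strongly interacting, and may use additional
degrees of freedom. We do not prove the first half of the prediction. If it is
granted, the three moduli are optimal.

Let us explain the difficulty. If the phase $\nu=8$ could be trivialized, then
applying the trivialization in a half-space would produce a symmetric surface
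without anyons, that is, an invertible two-dimensional state $Y$. Physical
arguments exclude such a surface by relating its chiral central charge to the
statistics of its vortices. For lattice states we cannot assume this relation,
and invertible states have not been classified. The danger is concrete: one
expects that an invertible spin state with half the central charge of the $E_8$
state would turn the $16$ into an $8$. So the proof may use only properties
that can be established for every invertible state.

The property we use is positivity, in the form of the identity $J^2=1$ for a
modular conjugation. We attach an index $\zeta\in\{\pm1,\pm i\}$ to a ray across
which one symmetry is changed into another, and prove three facts about it.
\begin{enumerate}
\item For every invertible $Y$, the exchange of the two copies in $Y\otimes Y$
can be changed into the fermion parity of one copy, with index $1$.
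\item The canonical purification of a short-range entangled mixed state with
time-reversal symmetry has an exchange symmetry of index $1$. Applied to the
surface of the phase $\nu=8$, this gives index $-1$ for the exchange in
$Y\otimes Y$.
\item If $Y$ is equivalent to its complex conjugate, then its fermion parity
cannot have index $-1$.
\end{enumerate}
The surface state satisfies the hypothesis of the third fact, so the three are
contradictory.

As for earlier work, the number $16$ has been derived from surface topological
orders and vortex condensation \cite{FCV13,WS14,MFCV14}, and from the
$\eta$-invariant of $\RR P^4$ \cite{KTTW15,Wit16}. Freed and Hopkins \cite{FH21}
proved the corresponding classification of reflection-positive invertible field
theories; see \cite{DKS26} for the map from free to interacting phases in that
framework. These results assume an effective description of the lattice system.
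Indices defined directly on the lattice are available in one dimension
\cite{BO21} and in two \cite{KS20,Oga21,Oga22,BBR24,Sop24}, and
\cite{JST26} gives a recent general framework for invertible phases. We are not
aware of a previous lattice proof of Theorem~\ref{thm:main} in any of the three
classes.

Several of our ingredients are borrowed. The index $\zeta$ is Connes'
obstruction \cite{Con77}, used for lattice systems by Ogata \cite{Oga21,Oga22}.
The statistics phase in the third fact goes back to Jones \cite{Jon80}, and
appears for flux insertions in \cite{KS20}. Sopenko introduced both permutations
of copies \cite{Sop24} and reflection positivity \cite{Sop25} into the study of
two-dimensional invertible states. The description of a permutation defect as
the vacuum of a covering is familiar for conformal nets \cite{LX04}. Finally,
our second fact replaces time reversal by a reflection, and the physical
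analysis of reflection-symmetric phases on their mirror plane is due to Song,
Huang, Fu and Hermele \cite{SHFH17}.

Section~\ref{sec:locality} sets up locality and the canonical purification, and
Section~\ref{sec:twists} defines the index. The three facts are proved in
Section~\ref{sec:three}. They are combined in Section~\ref{sec:2d} into a no-go
theorem in two dimensions, from which Theorem~\ref{thm:main} is deduced in
Section~\ref{sec:3d}. Section~\ref{sec:outlook} lists what remains open.

\paragraph{Notations and conventions}
\begin{itemize}
\item For a separable real Hilbert space $\calK$, the CAR algebra $\calA(\calK)$
is generated by self-adjoint operators $\gamma(f)$, linear in $f\in\calK$, with
$\gamma(f)^2=\|f\|^2$. An orthogonal map and the automorphism it induces are
denoted by the same letter. $F=-1$ is the fermion parity, and $K$ is the
antilinear automorphism fixing every $\gamma(f)$.
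\item All states and automorphisms are even. We write
$\ol\omega(a)=\ol{\omega(Ka)}$. A state is invariant under an antilinear $T$ if
$\omega(Ta)=\ol{\omega(a)}$.
\item Tensor products, commutation and commutants $N^c$ are understood in the
\emph{graded} sense. A \emph{factor} is a graded von Neumann algebra with
$M\cap M^c=\CC$. For a homogeneous unitary $v$ we put
$\Ad v(a)=(-1)^{|v||a|}vav^*$. An inner automorphism of a factor determines $v$
up to a phase.
\item A factor is \emph{full} if it is the algebra of all bounded operators on a
graded Hilbert space whose two parts are infinite dimensional. All full factors
are isomorphic, and their automorphisms are inner. If $R\subseteq M$ is full,
then $M=R\otimes(R^c\cap M)$.
\item $\omega\approx\omega'$ denotes quasi-equivalence, and the \emph{class} of a
state is its quasi-equivalence class. If the restriction of a pure state $\omega$
to a tensor factor with infinitely many modes is quasi-equivalent to a pure state
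$\omega_1$, the previous item gives $\omega\approx\omega_1\otimes\omega_2$ with
$\omega_2$ pure. A restriction of a factor state to a tensor factor is a factor
state.
\item A \emph{slice} of $x\in M\otimes P$ is $(\id\otimes\varphi)(x)\in M$, for a
homogeneous normal functional $\varphi$. If $x\neq0$, some slice is non-zero.
\end{itemize}

\section{Conical locality and doubling}\label{sec:locality}

\subsection{Invertible states}

A \emph{planar system} is a countable set of sites, each carrying a finite even
number of Majorana modes and a direction in $\bS^1$, such that every arc contains
the directions of infinitely many sites. The main example is $\ZZ^2$ with the
directions $x/|x|$. We also allow systems whose directions fill only an arc.
When copies of a system are stacked, corresponding sites are merged.

For an arc $I$, let $\calA_I$ be the algebra of the sites with direction in $I$.
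Given a state, $M_I$ is the weak closure of $\calA_I$ in its GNS representation.
Two states are quasi-equivalent \emph{on $I$} if their restrictions to $\calA_I$
are. We write $D\Subset I$ if the closure of $D$ lies in the interior of $I$, and
$I^\delta$ for the $\delta$-neighborhood of $I$. Arcs are oriented from left to
right.

\begin{defn}[circuits]
A \emph{gate} is an automorphism of the algebra of a set of sites, and its width
is the diameter of the set of their directions. A \emph{layer} is a product of
finitely many gates on disjoint sets. A \emph{$\delta$-circuit} is a finite
product of layers whose largest widths add up to at most $\delta$. An
automorphism is \emph{conical} if, for every $\delta>0$, it is a $\delta$-circuit
up to conjugation by an even unitary of the CAR algebra.
\end{defn}

A $\delta$-circuit $\alpha$ satisfies
$\alpha^{\pm1}(\calA_I)\subseteq\calA_{I^\delta}$. We write $\alpha_I$ for the
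circuit formed by those of its gates that lie in $I$.

Conical automorphisms come from local dynamics. Consider a subset of $\ZZ^d$ with
a bounded number of modes per site. An \emph{interaction} is a family of even
self-adjoint operators $\Phi_t(X)$, supported in finite sets $X$ and piecewise
continuous in $t\in[0,1]$, such that
\begin{equation}\label{eq:interaction}
\sup_{t,x}\sum_{X\ni x}\|\Phi_t(X)\|(1+\diam X)^n<\infty\qquad(n\ge0).
\end{equation}
Its time-one evolution is called a \emph{locally generated automorphism} (LGA).
LGAs form a group. The next lemma is a version of the factorization property in
\cite{Oga21}, and is proved in Appendix~\ref{app}. In it, directions lie in
$\bS^{d-1}$.

\begin{lem}\label{lem:LGA}
Let $\alpha$ be an LGA on a subset of $\ZZ^d$.
\begin{enumerate}
\item[(a)] For every $\delta>0$, $\alpha$ is a $\delta$-circuit up to conjugation
by an even unitary.
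\item[(b)] Let $U\subseteq\bS^{d-1}$ be open, and let $\alpha'$ be generated by
those terms of the interaction that lie in the cone over $U$. On the cone over
any compact subset of $U$, $\alpha$ and $\alpha'$ agree up to conjugation by an
even unitary.
\end{enumerate}
\end{lem}

\begin{defn}[tame and invertible states]
A state $\omega$ of a planar system is \emph{tame} if, for every finite partition
of the directions into arcs (\emph{cells}) and every $\delta>0$,
\begin{equation}\label{eq:presentation}
\omega\approx\sigma\circ\alpha ,
\end{equation}
where $\alpha$ is a $\delta$-circuit and $\sigma$ is a product of factor states
of the cells. A pure state is \emph{short-range entangled} (SRE) if this holds
with the states of the cells pure. A pure state $\omega$ is \emph{invertible} if
$\omega\otimes\omega'$ is SRE for some pure $\omega'$.
\end{defn}

These properties are preserved by stacking, by complex conjugation and by conical
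automorphisms. Given \eqref{eq:presentation} and a union of cells $I$, we put
\[
\widehat\calA_I=\alpha^{-1}(\calA_I),\qquad R_I=\pi_\omega(\widehat\calA_I)''.
\]
Then $\pi_\omega(\calA)''$ is the tensor product of the algebras $R_I$ of the
cells, and $R_I$ is full if $\sigma$ is pure on $I$. Moreover
$M_{I_0}\subseteq R_I\subseteq M_{I^\delta}$ whenever $I_0^\delta\subseteq I$. We
always choose the cells first and then take $\delta$ small.

\begin{lem}\label{lem:restriction}
Suppose that \eqref{eq:presentation} holds and that the arc $I$ is a union of at
least two cells, as is its complement if the system fills the circle. Then
$\omega|_I\approx\sigma'\circ\alpha_I$, where $\sigma'$ is a product of factor
states of the cells of $I$. It differs from $\sigma$ only in the cells adjacent
to the complement of $I$. In particular, restrictions of tame states to arcs are
tame.
\end{lem}
\begin{proof}
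Write $\alpha=\beta\circ(\alpha_I\otimes\alpha_{I^c})$. Then $\beta$ is a product
of conjugates of the deleted gates. Each of these is supported within $2\delta$
of a point where $I$ meets $I^c$, so it acts only on the two cells adjacent to
that point. Take $\sigma'=(\sigma\circ\beta)|_I$.
\end{proof}

\subsection{The double of a state}

Let $\omega$ be a factor state of $\calA(\calK)$, and let $M=\pi_\omega(\calA)''$.
We use the standard form $L^2(M)$ with its modular conjugation $J$
\cite{Haa75}. Every linear or antilinear isomorphism between von Neumann algebras
has a canonical unitary or antiunitary implementation, which intertwines the
modular conjugations. Let $\Gamma$ be the canonical implementation of $F$, and
put
\[
\calJ=\tfrac1{\sqrt2}(1+i\Gamma)J,\qquad \ti a=\calJ a\calJ\qquad(a\in M).
\]
Then $\calJ$ is an even antiunitary with $\calJ^2=1$. We have $\ti a=JaJ$ for even
$a$ and $\ti a=i\Gamma JaJ$ for odd $a$, so that $\ti M=M^c$. For an even unitary
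$v\in M$, the canonical implementation of $\Ad v$ is $v\ti v$.

The operators $\gamma(f)$ and $\ti\gamma(f)$ form a representation of
$\calA(\calK\oplus\calK)$. It is irreducible because $M$ is a factor, and it
depends only on the class of $\omega$. We call it, or its class of pure states,
the \emph{double} $\omega^\sharp$. This is the canonical purification of
$\omega$. To display the two families of generators we write
$\omega^\sharp(\gamma,\ti\gamma)$.

\begin{lem}\label{lem:double}
\begin{enumerate}
\item[(a)] $(\omega_1\otimes\omega_2)^\sharp\approx\omega_1^\sharp\otimes
\omega_2^\sharp$ and $(\omega\circ\alpha)^\sharp\approx\omega^\sharp\circ
(\alpha\otimes K\alpha K)$. Hence the double of a tame state is SRE.
\item[(b)] If $\omega$ is pure, then $\omega^\sharp\approx\omega\otimes\ol\omega$.
The double of the trace is the Gaussian state with
$\langle\gamma(f)\ti\gamma(g)\rangle=-i(f,g)$.
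\item[(c)] $\ol{\omega^\sharp}(x,y)\approx\omega^\sharp(y,x)$ and
$(\ol\omega)^\sharp(x,y)\approx\omega^\sharp(y,-x)$.
\item[(d)] Suppose that the class of $\omega$ is invariant under $T=OK$, where
$O$ is orthogonal and $O^2=-1$. Let $\omega^T$ denote $\omega^\sharp$ written in
the generators $\gamma(f)$ and $\gamma'(f)=-\ti\gamma(Of)$. Then the class of
$\omega^T$ is invariant under the exchange $s:\gamma\leftrightarrow\gamma'$. If
$\omega$ is pure, then $\omega^T\approx\omega\otimes\omega$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\xi$ be the vector in the natural cone of a faithful even normal state, with
modular operator $\Delta$. Then
$\langle\xi,a\ti b\xi\rangle=c_b\langle\xi,a\Delta^{1/2}b^*\xi\rangle$, where
$c_b=1$ for even $b$ and $c_b=-i$ for odd $b$. The modular group of a product of
even states is the product of the modular groups, and the factor $(-i)^2$ cancels
the sign arising from the exchange of two odd elements. This gives the first
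formula in (a), and also the statement on the trace. The second formula in (a)
follows from the canonical implementation of $\alpha$. For pure $\omega$, the
vector representing $\omega$ in the natural cone has the pure marginals $\omega$
and $\ol\omega$, which completes (b).

The first formula in (c) is implemented by $\calJ$. The canonical implementation
$\Theta$ of an antilinear isomorphism $OK$ intertwines $J$ and $\Gamma$, so it
acts by
\[
\gamma(f)\mapsto\gamma(Of),\qquad \ti\gamma(f)\mapsto-\ti\gamma(Of).
\]
With $O=1$ this gives
$(\ol\omega)^\sharp(x,y)\approx\ol{\omega^\sharp}(x,-y)\approx\omega^\sharp(-y,x)$,
and the second formula follows by applying $F$. In (d), the unitary $\Theta\calJ$
maps $\gamma(f)$ to $\gamma'(f)$, and maps $\gamma'(f)$ to
$-\gamma(O^2f)=\gamma(f)$. The last claim follows from (b).
\end{proof}

We have no control over the double along the rays at which a state has been cut.
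None is needed, because a cut has no effect in other directions.

\begin{lem}[doubling is local]\label{lem:local}
Let $\omega$ be a tensor factor of a tame state, and let $I$ be an arc. Then
$(\omega|_I)^\sharp\approx\omega^\sharp$ on every arc $I_0\subseteq I$ that has
positive distance from the directions of the system outside $I$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:double}(a) we may assume that $\omega$ is tame. Choose the cells
adjacent to the complement of $I$ disjoint from $I_0^\delta$. By
Lemma~\ref{lem:restriction}, the two doubles are
$\sigma'^\sharp\circ(\alpha_I\otimes K\alpha_IK)$ and
$\sigma^\sharp\circ(\alpha\otimes K\alpha K)$. The two circuits agree on the
algebra of $I_0$, and the two product states agree on that of $I_0^\delta$.
\end{proof}

\section{Twists and their index}\label{sec:twists}

In this section $\omega$ is an invertible state of a planar system on the whole
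circle, and $\Sigma$ is a closed proper arc. A \emph{symmetry} is an on-site
automorphism $g$ with $g^2=\id$ that preserves the class of $\omega$. It extends
to each $M_I$.

\begin{defn}[twists]
A \emph{twist from $g_-$ to $g_+$}, with \emph{wall} $D\Subset\Sigma$, is an
automorphism of $M_\Sigma$ that equals the symmetry $g_-$ on the part of $\Sigma$
to the left of $D$, and the symmetry $g_+$ on the part to the right of $D$. A
\emph{stable twist} of $\omega$ is a twist of $\omega\otimes\omega_s$, for some
invertible state $\omega_s$ on which $g_\pm$ act trivially.
\end{defn}

\begin{lem}\label{lem:basic}
Let $D\Subset D'\subseteq\Sigma$.
\begin{enumerate}
\item[(a)] An operator on the GNS space that commutes with $M_{D^c}$ lies in
$M_{D'}$. This also holds for an SRE state of a system over an arc.
\item[(b)] A twist with wall $D$ preserves $M_{D'}$.
\item[(c)] A twist from $\id$ to $\id$ with wall $D$ equals $\Ad v$ for a
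homogeneous unitary $v\in M_{D'}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\omega\otimes\omega'$ be SRE, and denote the algebras of $\omega'$ by $P_I$.
Choose a cell $I$ with $D\Subset I\Subset D'$.

(a) If $x$ commutes with $M_{D^c}$, then $x\otimes1$ commutes with
$M_{D^c}\otimes P_{D^c}$, which contains $R_{I^c}$. So
$x\otimes1\in R_I\subseteq M_{D'}\otimes P_{D'}$. Now take a slice.

(b) For a twist $\beta$, the algebra $\beta(M_D)$ commutes with
$\beta(M_{\Sigma\setminus D})=M_{\Sigma\setminus D}$. It lies in $M_\Sigma$, so it
also commutes with $M_{\Sigma^c}$. By (a) it lies in $M_{D'}$, and so
$\beta(M_{D'})\subseteq M_{D'}$. The same applies to $\beta^{-1}$.

(c) The algebra of $\Sigma$ in the stacked system is generated by
$\alpha_\Sigma^{-1}(\calA_I)=\widehat\calA_I$ and by
$\alpha_\Sigma^{-1}(\calA_{\Sigma\setminus I})\subseteq\calA_{\Sigma\setminus D}$.
Thus $M_\Sigma\otimes P_\Sigma=R_I\otimes N$, where $N$ is fixed pointwise by
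$\beta\otimes\id$. So $\beta\otimes\id$ preserves the full factor $R_I$, and is
inner. A non-zero slice $x\in M_\Sigma$ of the implementing unitary satisfies
$xa=(-1)^{|x||a|}\beta(a)x$ for all homogeneous $a\in M_\Sigma$. Then $x^*x$ and
$xx^*$ are central, so $x$ is a multiple of a unitary $v$ with $\beta=\Ad v$. By
(a), $v\in M_{D'}$.
\end{proof}

By (b), a twist may be restricted to any smaller arc that contains its wall in
the interior. By (c), two twists from $g_-$ to $g_+$ differ by an inner
automorphism, and the square of a twist is inner.

\begin{defn}[the index]
Let $\beta$ be an automorphism of a factor with $\beta^2=\Ad v$. Since $\beta(v)$
also implements $\beta^2$, there is a phase $\zeta(\beta)$ with
\[
\beta(v)=\zeta(\beta)\,v .
\]
\end{defn}

Since $\beta^2(v)=(-1)^{|v|}v$, we have
\begin{equation}\label{eq:parity}
\zeta(\beta)^2=(-1)^{|v|}.
\end{equation}
A symmetry, regarded as a twist from itself to itself, has index $1$.

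\begin{lem}[rules for the index]\label{lem:rules}
\begin{enumerate}
\item[(a)] $\zeta(\Ad w\circ\beta)=\zeta(\beta)$ for every homogeneous unitary
$w$.
\item[(b)] $\zeta(\beta_1\otimes\beta_2)=\zeta(\beta_1)\zeta(\beta_2)$.
\item[(c)] Let $\beta_1$ be a twist from $g_0$ to $g_1$, and let $\beta_2$ be a
twist from $g_1$ to $g_2$ whose wall lies strictly further right. Then
$\beta_1g_1\beta_2$ is a twist from $g_0$ to $g_2$ with index
$\zeta(\beta_1)\zeta(\beta_2)$.
\item[(d)] Let $\alpha$ be a $\delta$-circuit commuting with $g_\pm$, with
$\delta$ small. If $\beta$ is a twist of $\omega$, then $\alpha^{-1}\beta\alpha$
is a twist of $\omega\circ\alpha$ with the same index, on a slightly smaller arc
and with a slightly larger wall.
\end{enumerate}
\end{lem}
\begin{proof}
In (a) the square is implemented by $v'=w\beta(w)v$. Using
$\beta^2(w)v=(-1)^{|v||w|}vw$, we find
\[
\Ad w\bigl(\beta(v')\bigr)
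=\zeta(\beta)(-1)^{|v||w|}\Ad w\bigl(\beta(w)vw\bigr)=\zeta(\beta)v'.
\]
For (c), cut $\Sigma$ at a point between the walls. By Lemma~\ref{lem:basic}(b),
$\beta_1g_1\beta_2$ acts as $\beta_1$ on the left part and as $\beta_2$ on the
right part. So in both (b) and (c) the square is implemented by $v_1v_2$, and the
index is the product. Statement (d) follows from
$\alpha^{\pm1}(\calA_I)\subseteq\calA_{I^\delta}$ and from
Lemma~\ref{lem:basic}(b),(c).
\end{proof}

We shall need to remove the auxiliary state from a stable twist. Say that
$\omega$ has \emph{spare modes} if it has a tensor factor that is a pure product
state over the sites of a planar system. Then every $M_I$ contains a full factor.

\begin{lem}[descent]\label{lem:descent}
Suppose that $\omega$ has spare modes and has a stable twist with wall $D$. If
$D\Subset D'\Subset\Sigma$, then $\omega$ has a twist between the same
symmetries, with wall $D'$ and with the same index.
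\end{lem}
\begin{proof}
Let $\beta$ be a twist of $\omega\otimes\omega_s$, and denote the algebras of
$\omega_s$ by $P_I$. Add a second copy of $\omega_s$, and let $t$ exchange the two
copies. Both $\beta\otimes\id$ and $t(\beta\otimes\id)t$ are twists from $g_-$ to
$g_+$. So they differ by $\Ad u$, with $u$ in the algebra of $D'$. The second
twist is the identity on $P_\Sigma$, and hence $\beta=\Ad u$ on $P_\Sigma$.
Slicing $u$ over the second copy gives a non-zero homogeneous element $x$ of
$Q=M_{D'}\otimes P_\Sigma$ with
\[
xb=(-1)^{|x||b|}\beta(b)x\qquad(b\in P_\Sigma).
\]
By Lemma~\ref{lem:basic}(b), $\beta(Q)=Q$.

Let $C$ be the commutant of $\{b\oplus\beta(b):b\in P_\Sigma\}$ in the
$2\times2$ matrices over $Q$. Its diagonal corners are the factors $M_{D'}$ and
$\beta(M_{D'})$, and $x$ lies in an off-diagonal corner. So $C$ is a factor. Each
diagonal corner contains a full factor. Hence the two diagonal projections are
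properly infinite in the even part $C_0$, and they commute with an odd unitary
$y\in C$. Their central supports in $C_0$ then commute with $C=C_0+C_0y$, and so
they equal $1$. Since the predual is separable, the two projections are
equivalent in $C_0$. That is, there is an even unitary $w\in Q$ with
$\beta=\Ad w$ on $P_\Sigma$.

The automorphism $\Ad w^*\circ\beta$ fixes $P_\Sigma$ pointwise, so it has the
form $\beta_0\otimes\id$. Since $w$ commutes with $M_{\Sigma\setminus D'}$,
$\beta_0$ is a twist with wall $D'$. Its index is $\zeta(\beta)$ by
Lemma~\ref{lem:rules}(a),(b).
\end{proof}

\section{Three constraints on invertible states}\label{sec:three}

We state the three results first. In the first two, the arcs $D\Subset\Sigma$ are
arbitrary.

\begin{thm}[exchange and parity]\label{thm:exchange}
For every invertible state $Y$, the state $Y\otimes Y$ has a stable twist of
index $1$, with wall $D$, from the exchange $s$ of the two copies to the parity
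$F_2=\id\otimes F$ of the second copy.
\end{thm}

\begin{thm}[time reversal and exchange]\label{thm:T}
Let $T=O_0K$, where $O_0$ is on-site and $O_0^2=-1$. Let $\varrho$ be a factor
state with $T$-invariant class, such that $\varrho\otimes\omega'$ is tame for
some invertible $\omega'$. Then $\varrho^T$ is invertible, and it has a stable
twist of index $1$, with wall $D$, from $\id$ to $s$.
\end{thm}

\begin{thm}[non-chiral states]\label{thm:real}
Let $Y$ be invertible, with $Y\approx\ol Y\circ\alpha$ for a conical
automorphism $\alpha$. Then $Y$ cannot have two twists from $\id$ to $F$, with
disjoint closed walls, that both have index $-1$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:exchange}]
We build a bimodule that is twisted by $s$ at the left end of $\Sigma$ and by
$F_2$ at the right end. It is itself a double, so it carries an antiunitary
involution, and this will force the index to be $1$.

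\emph{Step 1: doubling twice.} Write $\Sigma=[p,q]$, and let $\Sigma^+=[p,q^+]$
be a proper arc that extends $\Sigma$ to the right. Put
\[
L=(Y|_\Sigma)^\sharp,\qquad \Omega=(Y|_{\Sigma^+})^\sharp,\qquad
\calX_0=(\Omega|_\Sigma)^\sharp .
\]
Call the generators of $\Omega$ $(x,y)$, so that those of $\calX_0$ are
$(x,y,\ti x,\ti y)$. All states that occur here are tensor factors of tame
states, so Lemma~\ref{lem:local} applies to them.

Consider an arc $[p,q']$ with $q'<q$. There
$\calX_0\approx\Omega^\sharp\approx\Omega\otimes\ol\Omega$, because $\Omega$ is
pure. Also $\Omega\approx L$ there. By Lemma~\ref{lem:double}(c),
\begin{equation}\label{eq:nearp}
\calX_0\approx L(x,y)\otimes L(\ti y,\ti x)\qquad\text{on }[p,q'].
\end{equation}
Next consider $[p',q]$ with $p<p'$, and let $\Sigma^-=[p'',q]$ with $p<p''<p'$.
On $\Sigma^-$ we have $\Omega\approx Y^\sharp\approx Y\otimes\ol Y$. Therefore, on
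$[p',q]$,
\[
\calX_0\approx(\Omega|_{\Sigma^-})^\sharp
\approx\bigl((Y\otimes\ol Y)|_{\Sigma^-}\bigr)^\sharp
\approx\bigl((Y\otimes\ol Y)|_{\Sigma}\bigr)^\sharp .
\]
By Lemma~\ref{lem:double}(a),(c),
\begin{equation}\label{eq:nearq}
\calX_0\approx L(x,\ti x)\otimes L(\ti y,-y)\qquad\text{on }[p',q].
\end{equation}

Choose an invertible $\omega_s$ such that $S=Y\otimes Y\otimes\omega_s$ is SRE.
From now on $\calA_\Sigma$ and $M=M_\Sigma$ refer to $S$. Let
$\calX=(\Omega|_\Sigma\otimes\omega_s|_\Sigma)^\sharp$, and denote its involution
$\calJ$ by $\calJ_\calX$. We let $\calA_\Sigma$ act on $\calX$ by using $x$ for
the first copy of $Y$, $\ti y$ for the second copy, and the untilded generators
for $\omega_s$. Put $b^r=\calJ_\calX b\calJ_\calX$. The elements $b^r$ are
generated by $\ti x$, by $y$ and by the tilded generators of $\omega_s$. So the
elements $a$ and $b^r$ together act irreducibly on $\calX$. Now
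\eqref{eq:nearp} and \eqref{eq:nearq} say that $\calX$ is quasi-equivalent to the
following representations on $L^2(M)$:
\begin{equation}\label{eq:twisted}
ab^r\mapsto a\,\ti{s(b)}\quad\text{on }[p,q'],\qquad\qquad
ab^r\mapsto a\,\ti{F_2(b)}\quad\text{on }[p',q].
\end{equation}

\emph{Step 2: $\calX$ comes from a twist.} Divide $\Sigma$ into three consecutive
arcs $I_1,I_2,I_3$ with $I_2\Subset D$, and divide $I_2$ into two cells at its
midpoint. By Lemma~\ref{lem:restriction}, $S|_\Sigma$ has a presentation
\eqref{eq:presentation} in which
\[
M=R_1\otimes R_2\otimes R_3,\qquad R_j=(\widehat\calA_{I_j})'',
\]
and $R_2$ is full. Form a circuit $\alpha'$ from the gates of $s\alpha s$ to the
left of the midpoint and the gates of $F_2\alpha F_2$ to its right. Applying
$\alpha'^{-1}$ to the three algebras $\calA_{I_j}$ gives a decomposition
\[
\calA_\Sigma=s(\widehat\calA_{I_1})\otimes\calB\otimes F_2(\widehat\calA_{I_3}),
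\qquad\calB\subseteq\calA_D .
\]

By \eqref{eq:twisted}, the algebras $\widehat\calA_{I_1}$ and
$s(\widehat\calA_{I_1})^r$ generate on $\calX$ the full factor of all operators
on $L^2(R_1)$. Likewise $\widehat\calA_{I_3}$ and $F_2(\widehat\calA_{I_3})^r$
generate that of $L^2(R_3)$. These two factors commute, so
\[
\calX=L^2(R_1)\otimes\calX'\otimes L^2(R_3),
\]
and $\widehat\calA_{I_2}$ and $\calB^r$ together act irreducibly on $\calX'$. By
\eqref{eq:twisted} again, $\widehat\calA_{I_2}$ generates a copy of the full
factor $R_2$. So $\calB^r$ generates its commutant on $\calX'$. This commutant is
a type I factor with inner grading, and it contains an infinite CAR algebra, so
it is full. Using \eqref{eq:twisted} once more, the weak closure $R'$ of $\calB$
in $M$ is full.

The algebras $s(R_1)$ and $F_2(R_3)$ lie in the two tensor factors of $M$ on
either side of the midpoint, and together with $R'$ they generate $M$. Hence
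$M=s(R_1)\otimes R'\otimes F_2(R_3)$. Choose an isomorphism $\theta_2:R_2\to R'$,
and define
\[
\theta=s|_{R_1}\otimes\theta_2\otimes F_2|_{R_3}.
\]
This is a twist from $s$ to $F_2$ with wall $D$. A full factor has only one
irreducible normal representation. So we may identify $\calX$ with $L^2(M)$ in
such a way that each $a\in M$ acts as usual and $\theta(b)^r=\ti b$. The
identification preserves the grading operator up to a sign.

\emph{Step 3: the index.} We now have an even antiunitary $\calJ_\calX$ on
$L^2(M)$ with
\begin{equation}\label{eq:JX}
\calJ_\calX^2=1,\qquad\calJ_\calX\,\theta(b)\,\calJ_\calX=\ti b\qquad(b\in M).
\end{equation}
Let $U$ be the canonical implementation of $\theta^{-1}$, which commutes with
$\calJ$. The antiunitaries $\calJ_\calX$ and $\calJ U$ act in the same way on $M$.
Hence $\calJ_\calX=v\calJ U$ for an even unitary $v\in M$. By \eqref{eq:JX},
\[
\theta(b)=\calJ_\calX\ti b\,\calJ_\calX^{-1}=v\,\theta^{-1}(b)\,v^*,
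\]
so $\theta^2=\Ad v$. Then $U^2$ is the canonical implementation of $\Ad v^*$,
which is $v^*\ti v^*$. Finally,
\[
1=\calJ_\calX^2=v\,\ti{\theta^{-1}(v)}\,U^2=\ti{\theta^{-1}(v)}\,\ti v^* .
\]
Thus $\theta(v)=v$, and $\zeta(\theta)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:T}]
By Lemma~\ref{lem:double}, $\varrho^T\otimes\omega'\otimes\ol{\omega'}$ is SRE,
so $\varrho^T$ is invertible. Choose a proper arc $\Sigma'$ with
$\Sigma\Subset\Sigma'$. Since $T$ is on-site, the class of $\varrho|_{\Sigma'}$ is
$T$-invariant. So we may form
\[
\Phi=(\varrho|_{\Sigma'})^T\otimes(\omega'|_{\Sigma'})^\sharp .
\]
This is an SRE state of a system over $\Sigma'$. Its class is invariant under
$s$, acting on the first factor. By Lemma~\ref{lem:local} it is quasi-equivalent
on $\Sigma$ to $\varrho^T\otimes\omega'\otimes\ol{\omega'}$.

Divide $\Sigma'$ into four consecutive cells $I_1,\dots,I_4$ with
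$I_2\cup I_3\Subset D$. The full factors $R_{I_1}$ and $s(R_{I_1})$ both lie in
$R_{I_1\cup I_2}$. So both have full commutants in $R=R_{I_1\cup I_2\cup I_3}$,
and $s|_{R_{I_1}}$ extends to an automorphism $\Ad u$ of $R$. Consider the
automorphism $\beta=\Ad u^*\circ s$ of the algebra of all operators on the GNS
space of $\Phi$. It is the identity to the left of $D$ and equals $s$ to the
right of $D$. By Lemma~\ref{lem:rules}(a) it has index $1$. By
Lemma~\ref{lem:basic}(a), $\beta$ preserves $M_\Sigma$, and the unitary
implementing $\beta^2$ lies in $M_\Sigma$. So $\beta|_{M_\Sigma}$ is the required
twist.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:real}]
Suppose that $\beta$ and $\beta'$ are such twists, with the wall of $\beta$ on the
left. Enlarge both walls slightly whenever necessary. By
Lemma~\ref{lem:basic}(c), $\beta=\Ad u\circ\beta'$. If $u$ is odd, we compose
$\beta'$ with $\Ad\gamma(f)$, for a unit vector $f$ in its wall. So we may assume
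that $u$ is even.

Cut $\Sigma$ between the walls. On the left part $\beta'$ is the identity, and on
the right part $\beta$ equals $F$. Both twists preserve both parts, so they
commute. Hence $\beta$ commutes with $\Ad u$, and there is a phase $\varepsilon$
with
\[
\beta(u)=\varepsilon u,\qquad\beta'(u)=u^*\beta(u)u=\varepsilon u .
\]
Write $\beta'^2=\Ad v'$. By \eqref{eq:parity} $v'$ is even. It lies in the right
part, so $\beta(v')=v'$. Now $\beta^2$ is implemented by
$v=u\beta'(u)v'=\varepsilon u^2v'$, and therefore
\begin{equation}\label{eq:spin}
\varepsilon^2=\zeta(\beta)=-1 .
\end{equation}

We claim that $\varepsilon$ does not depend on the choice of the two twists. Any
other pair with these walls has the form $\beta_1=\Ad w\circ\beta$,
$\beta_1'=\Ad w'\circ\beta'$, with $w$ in the left part and $w'$ in the right
part. The new pair is related by $u_1=wuw'^*$, which is even exactly when
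$|w|=|w'|$. We have $\beta(w)=u\beta'(w)u^*=uwu^*$ and
$\beta(w')=(-1)^{|w'|}w'$. Hence
\[
\beta_1(u_1)=\varepsilon(-1)^{|w'|}\,w\,(uww'^*)\,w^*
=\varepsilon(-1)^{|w'|+|w||w'|}\,wuw'^*=\varepsilon u_1 ,
\]
as claimed.

Conjugation by $K$ turns $\beta,\beta'$ into twists of $\ol Y$, with phase
$\ol\varepsilon$. Replace $\alpha$ by a $\delta$-circuit, which commutes with $F$.
By Lemma~\ref{lem:rules}(d) we obtain twists of $Y$, on a slightly smaller arc,
whose phase is still $\ol\varepsilon$. So $\varepsilon=\ol\varepsilon$, which
contradicts \eqref{eq:spin}.
\end{proof}

\section{An anomalous time reversal in two dimensions}\label{sec:2d}

A \emph{complex structure} is an orthogonal map $O$ with $O^2=-1$. It defines a
pure Gaussian state $\varphi_O$ by
$\varphi_O(\gamma(f)\gamma(g))=(f,g)-i(f,Og)$. If $O'$ is another complex
structure, then $\varphi_O$ is invariant under $O'K$ exactly when $O$ and $O'$
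anticommute.

Fix an odd integer $k$. Let $P$ be a translation-invariant projection on
$\ell^2(\ZZ^2;\CC^N)$ with rapidly decaying kernel and Chern number $k$. Let
$\calK_1$ be this Hilbert space regarded as a real one, and let
$O_1=\pm i(2P-1)$, with the sign chosen so that $\varphi_{O_1}$ is the Fermi sea
of $P$. We take two copies:
\[
\calK=\calK_1\otimes\RR^2,\qquad O=O_1\otimes1 .
\]
The antilinear automorphism $OK$ squares to $F$. It is local, but not on-site.

\begin{thm}\label{thm:nogo}
Consider a planar system with modes $\calK_0\oplus\calK$, and let $O_0$ be an
on-site complex structure on $\calK_0$. No invertible state has a class that is
invariant under $(O_0\oplus O)K$.
\end{thm}

We need two facts about free fermions. The first is that $OK$ can be made on-site
by adding its opposite. Let $\sigma_1,\sigma_3$ be the real Pauli matrices and
let $\epsilon=\sigma_1\sigma_3$. On
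$\calK\oplus\calK=\RR^2\otimes\calK_1\otimes\RR^2$, consider
\[
E_1=\sigma_3\otimes O_1\otimes1=O\oplus(-O),\qquad
E_2=\epsilon\otimes1\otimes1,\qquad E_3=\sigma_1\otimes1\otimes\epsilon .
\]
These are mutually anticommuting complex structures, and $E_2$ and $E_3$ are
on-site. The exponential $G$ of a suitable real multiple of
$E_1E_2+E_2E_3+E_3E_1$ permutes them cyclically:
\begin{equation}\label{eq:G}
GE_1G^{-1}=E_2,\qquad GE_2G^{-1}=E_3 .
\end{equation}
The automorphism $G$ is an LGA, and it commutes with $K$. In particular
$\varphi_O\otimes\varphi_{-O}$ is SRE, so $\varphi_{\pm O}$ and
$\varphi_{\pm O_1}$ are invertible. The second fact is a form of Laughlin's
argument.

\begin{lem}\label{lem:Laughlin}
Let $D$ be a short arc centered at a coordinate direction, and let $\Sigma\Supset D$
not contain the opposite direction. Then $\varphi_{O}$ and $\varphi_{-O}$ each
have a twist from $F$ to $\id$ with wall $D$ and index $-1$.
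\end{lem}
\begin{proof}
By Lemma~\ref{lem:rules}(b) and \eqref{eq:parity}, it suffices to find a twist of
$\varphi_{O_1}$ whose square is implemented by an odd unitary. For $-O$ we
replace $P$ by $P^\perp$.

Let $\Lambda$ project onto the half-plane to the left of the given direction, and
let $\Lambda'$ project onto the perpendicular half-plane that contains $D$. Put
$\bar\Lambda=P\Lambda P+P^\perp\Lambda P^\perp$. We write $\equiv$ for equality
up to trace class operators. We have $e^{it\bar\Lambda}=e^{it\Lambda}U(t)$, where
$U(t)$ is generated by $e^{-it\Lambda}(\bar\Lambda-\Lambda)e^{it\Lambda}$. The
kernel of this generator decays rapidly away from the diagonal and away from the
boundary of $\Lambda$. Up to trace class, it is therefore the sum of its
compressions to the cone over $D$ and to a narrow opposite cone disjoint from
$\Sigma$. So $U(\pi)\equiv U_1U_2$, where $U_1$ and $U_2$ are unitaries acting in
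these two cones.

Put $B=e^{i\pi\Lambda}U_1$. Then $BU_2\equiv e^{i\pi\bar\Lambda}$, and the right
side commutes with $P$. By the Shale--Stinespring criterion \cite{Ara87}, the
automorphism induced by $BU_2$ preserves the class of $\varphi_{O_1}$. It
preserves $\calA_\Sigma$, where it agrees with the automorphism induced by $B$.
So it defines a twist $\beta$ from $F$ to $\id$ with wall $D$.

The square of $\beta$ is induced by $V=B^2$, which acts in the cone over $D$. The
unitary $(BU_2)^2\equiv e^{2\pi i\bar\Lambda}$ is the product of $V$ and a unitary
acting in the opposite cone. Hence
$V-1\equiv\Lambda'(e^{2\pi i\bar\Lambda}-1)\Lambda'$. The kernel of
$e^{2\pi i\bar\Lambda}-1$ is concentrated near the boundary of $\Lambda$, and that
of $[P,\Lambda']$ near the boundary of $\Lambda'$. So their products are trace
class. It follows that $[V,P]\equiv0$ and that
\[
PVP+P^\perp\equiv\Lambda'e^{2\pi iP\Lambda P}\Lambda'+1-\Lambda' .
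\]
The Fredholm index of the right side is $\pm k$, by Kitaev's formula for the
Chern number (\cite[Appendix C]{Kit06}; see also \cite{BSS23}). The unitary that
implements $V$ on the GNS space changes the charge by this index \cite{Ara87}, so
it is odd. Multiplying it by the grading operator gives an odd unitary $v$ such
that $V$ induces $\Ad v$. By Lemma~\ref{lem:basic}(a), $v\in M_\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nogo}]
Suppose that $Y$ is such a state. By stacking it with an invariant product state,
we may assume that it has spare modes. Add one more copy of $\calK$, with the
tracial state $\tau$, and put
\[
\varrho=Y\otimes\tau,\qquad T=\bigl(O_0\oplus O\oplus(-O)\bigr)K .
\]
The class of $\varrho$ is $T$-invariant. If $Y\otimes Y'$ is SRE, then
$\varrho\otimes Y'$ is tame.

We compute $\varrho^T$ with Lemma~\ref{lem:double}. On the last copy of $\calK$ we
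have $\gamma'(f)=\ti\gamma(Of)$, so
\[
\langle\gamma(f)\gamma'(g)\rangle=\langle\gamma'(f)\gamma(g)\rangle=-i(f,Og).
\]
The generators $(\gamma\pm\gamma')/\sqrt2$ are therefore uncorrelated, and are in
the states $\varphi_{\pm O}$. The exchange fixes the first family and changes the
sign of the second. Thus
\begin{equation}\label{eq:rhoT}
\varrho^T\approx Y\otimes Y\otimes\varphi_O\otimes\varphi_{-O},
\qquad\text{and the exchange acts as }s\otimes\id\otimes F .
\end{equation}

By \eqref{eq:G}, $T_0=GTG^{-1}$ is on-site. So Theorem~\ref{thm:T} applies to
$\varrho_0=\varrho\circ G^{-1}$ and $T_0$. We have
$\varrho^T\approx\varrho_0^{T_0}\circ(G\otimes G)$. Here $G$ may be replaced, in
both factors, by one and the same $\delta$-circuit, and the resulting circuit
commutes with the exchange. By Lemma~\ref{lem:rules}(d), the conclusion of
Theorem~\ref{thm:T} holds for $\varrho^T$.

Let $\Sigma$ be the arc of angles $[-\pi/4,3\pi/4]$. Near the angle $0$, choose
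three short consecutive walls, separated from each other, with the middle one
centered at $0$. On them we place the following stable twists of the state
\eqref{eq:rhoT}:
\[
\id\ \xrightarrow{\ \zeta=1\ }\ s\otimes\id\otimes F
\ \xrightarrow{\ \zeta=-1\ }\ s\otimes\id\otimes\id
\ \xrightarrow{\ \zeta=1\ }\ F_2\otimes\id\otimes\id .
\]
The first comes from Theorem~\ref{thm:T}, the second from
Lemma~\ref{lem:Laughlin}, and the third from Theorem~\ref{thm:exchange}. By
Lemma~\ref{lem:rules}(b),(c) they combine into a stable twist of the second copy
of $Y$, from $\id$ to $F$, with index $-1$. By Lemma~\ref{lem:descent}, $Y$ itself
has such a twist, with a short wall near the angle $0$. The same construction
gives a second one near the angle $\pi/2$.

On the other hand, $Y\approx\ol Y\circ(O_0\oplus O)$. The automorphism $O_0$ is
on-site and $O=e^{\pi O/2}$ is an LGA, so $O_0\oplus O$ is conical. This
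contradicts Theorem~\ref{thm:real}.
\end{proof}

\section{Interacting phases in three dimensions}\label{sec:3d}

We now consider systems on $\ZZ^3$ with a bounded number of modes per site. The
symmetries act on-site, by orthogonal maps composed with $K$ when they are
antilinear. In class DIII the only symmetry besides $F$ is $T=O_0K$, with
$O_0^2=-1$. An interaction is \emph{symmetric} if each $i\Phi_t(X)$ is invariant.
Its LGA then commutes with the symmetries.

\begin{defn}[interacting phases]\label{def:phase}
Two symmetric pure states are \emph{in the same phase} if, after each has been
stacked with a symmetric pure product state, they are related by an LGA with a
symmetric interaction. The two stacked systems are identified by an on-site
orthogonal map that intertwines the symmetries. A state is \emph{trivial} if it
is in the phase of a product state.
\end{defn}

This is the usual definition. A smooth and uniformly gapped path of symmetric
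short-range Hamiltonians yields such an LGA by quasi-adiabatic continuation
\cite{BMNS12,NSY18,MO20}. The relation is an equivalence relation. It is
compatible with stacking, and it persists when sites are grouped into larger unit
cells.

We use the following form of the free classification \cite{Kit09}.
Translation-invariant Gaussian states in class DIII are classified, up to stable
homotopy, by the winding number $\nu\in\ZZ$ and by six weak indices in $\ZZ_2$.
The weak indices vanish once the unit cell is doubled in all three directions,
while $\nu$ is unchanged. A smooth homotopy is implemented by a symmetric
quadratic LGA. So, after this regrouping, states with the same $\nu$ are in the
same phase, and those with $\nu=0$ are trivial.

\subsection{A layered model}

Let $k$, $\calK$ and $O$ be as in Section~\ref{sec:2d}. At each height $z\in\ZZ$
place two copies $\calK_z^\pm$ of $\calK$, and let $T$ act on $\calK_z^\pm$ as
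$\pm OK$. Let $\psi_k$ be the Gaussian state with complex structure $E_2$ on each
of the \emph{shifted} pairs $\calK_{z+1}^+\oplus\calK_z^-$. It is $T$-invariant,
since $E_1$ and $E_2$ anticommute. After the change of coordinates $G$ on each
\emph{unshifted} pair $\calK_z^+\oplus\calK_z^-$, time reversal is on-site, by
\eqref{eq:G}. In these coordinates $\psi_k$ is a translation-invariant Gaussian
state of class DIII.

\begin{lem}\label{lem:winding}
The winding number of $\psi_k$ is $\pm8k$.
\end{lem}
\begin{proof}
Let $\Pi(p_1,p_2)$ be the Bloch projection onto the positive spectral subspace of
$iO$, acting on the complexification of $\calK$. Each copy of $O_1$ contributes a
band and its conjugate hole band, so $\Pi$ has Chern number $\pm4k$. The chiral
operator is $iE_1$. Its positive subspace consists of the range of $\Pi$ in
$\calK^+$ and the range of $\Pi^\perp$ in $\calK^-$. The flat Hamiltonian of
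$\psi_k$ moves the first of these one layer down, and the second one layer up. Up
to factors that do not depend on $p_3$, its off-diagonal block is therefore
\[
e^{ip_3}\Pi+e^{-ip_3}\Pi^\perp .
\]
The winding number is additive, and it vanishes for factors independent of $p_3$,
including those coming from $G$. For $e^{ip_3}\Pi+\Pi^\perp$ it equals the Chern
number of $\Pi$, up to a sign fixed by the orientation. As $\Pi^\perp$ has the
opposite Chern number, the total is $\pm8k$.
\end{proof}

\begin{thm}\label{thm:eight}
For odd $k$, the state $\psi_k$ is not trivial.
\end{thm}
\begin{proof}
Suppose that $\psi_k\otimes\sigma_1=\sigma_0\circ\alpha$, where $\sigma_0$ and
$\sigma_1$ are $T$-invariant pure product states and $\alpha$ is a symmetric LGA.
Let $\alpha_+$ be generated by the terms that lie in $\{x_3>0\}$, and put
$\Psi=\sigma_0\circ\alpha_+$. This is a $T$-invariant pure state, and it equals
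$\sigma_0$ on $\{x_3<0\}$. By Lemma~\ref{lem:LGA}(b), it is quasi-equivalent to
$\psi_k\otimes\sigma_1$ on the cone of latitudes $\ge\pi/24$.

We change coordinates in the upper half-space. For all $z\ge0$ we undo $G$ on the
unshifted pairs, move $\calK_{z+1}^+$ down to height $z$, and apply $G$ to the
shifted pairs. The layer $\calK_0^+$ is left without a partner. By \eqref{eq:G},
the new coordinates have the following properties.
\begin{enumerate}
\item Time reversal is on-site, except on $\calK_0^+$, where it is $OK$.
\item On the shifted pairs with $z\ge0$, $\psi_k$ is a product state.
\item $\Psi$ is still of the form $\sigma\circ\alpha'$, with $\sigma$ a pure
product state and $\alpha'$ an LGA. Indeed, on-site unitaries turn $\sigma_0$
into a state that is a product for both the old and the new sites, and a bounded
displacement of modes preserves \eqref{eq:interaction}.
\end{enumerate}
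By Lemma~\ref{lem:LGA}(a), the change of coordinates preserves quasi-equivalence
on a cone, provided that the cone is narrowed slightly. So $\Psi$ is
quasi-equivalent to a pure product state on the cone of latitudes $>\pi/6$, and
also on the cone of latitudes $<-\pi/6$. Splitting off these two cones, one after
the other, we find that the restriction of $\Psi$ to the band
\[
B=\{|\text{latitude}|\le\pi/6\}
\]
is quasi-equivalent to a pure state $Y$. We count the origin as part of $B$. The
band contains the layer $\calK_0^+$, and its algebra is $T$-invariant. Hence the
class of $Y$ is invariant under $T$, which has the form $(O_0\oplus O)K$ on $B$.

Regard $B$, and the wider band $B'=\{|\text{latitude}|<\pi/4\}$, as planar
systems by using the longitude as the direction. Let $\alpha''$ be generated by
those terms of the interaction of $\alpha'$ that lie in $B'$, and let
$Z=\sigma|_{B'}\circ\alpha''$. In $B'$, a gate of small width on $\bS^2$ has small
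width in longitude. So $Z$ is SRE, by Lemma~\ref{lem:LGA}(a). By
Lemma~\ref{lem:LGA}(b), its restriction to $B$ is quasi-equivalent to that of
$\Psi$, and hence to the pure state $Y$. Therefore $Z\approx Y\otimes Y'$ with
$Y'$ pure, and $Y$ is invertible. This contradicts Theorem~\ref{thm:nogo}.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider class DIII first, and suppose that $\nu\not\equiv\nu'$ modulo $16$. Stack
both states with a Gaussian state of winding number $-\nu'$. After regrouping,
this shows that a Gaussian state of winding number $\nu-\nu'$ is trivial. Write
$\nu-\nu'=2^jk$ with $k$ odd and $0\le j\le3$. Stacking $2^{3-j}$ copies gives a
trivial Gaussian state of winding number $8k$. By Lemma~\ref{lem:winding} and the
free classification, after a further regrouping one of the states $\psi_{\pm k}$
is trivial. The proof of Theorem~\ref{thm:eight} is unaffected by regrouping,
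which changes only the bounded size of the sites. So this is a contradiction.

In classes AIII and CI the symmetry group contains an antilinear $T$ with
$T^2=F$. States in the same phase remain in the same phase when the other
symmetries are forgotten. A state with invariant $\nu$ then becomes a state of
class DIII with winding number $2\nu$ in class AIII, and $4\nu$ in class CI
\cite{SRFL08,WS14}. The result for class DIII gives the moduli $8$ and $4$.
\end{proof}

\section{Remaining problems}\label{sec:outlook}

Theorem~\ref{thm:main} bounds the interacting classification from below. We have
not constructed the interactions that should trivialize sixteen copies, and we
say nothing about phases that have no free representative. The two $\ZZ_2$
entries in dimension three, in classes AII and CII, are not treated either. They
are protected by charge or spin conservation, and become trivial when only $T$ is
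retained.

After Lemma~\ref{lem:LGA}, the argument uses locality only through circuits on
cones, and these circuits need no uniform control in the radial direction. This
suggests that it may extend to the mobility gap regime discussed in \cite{CS23}.
What is missing is an analogue of Lemma~\ref{lem:LGA} for paths of interacting
localized ground states.

\appendix

\section{Locally generated automorphisms are conical}\label{app}

We use two standard consequences of the Lieb--Robinson bound for even
interactions \cite{NSY18}.
\begin{enumerate}
\item Split an interaction as $\Phi=\Phi'+\Phi''$, and let $\alpha'_t$ be
generated by $\Phi'$. Then $\alpha=\alpha''\circ\alpha'$, where $\alpha''$ is
generated by $\alpha'_t(\Phi''_t)$. Each $\alpha'_t(\Phi''_t(X))$ is a sum of even
terms supported in the successive neighborhoods of $X$, and these terms again
satisfy \eqref{eq:interaction}.
\item Deleting terms whose norms are summable, uniformly in $t$, changes an LGA
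by conjugation with an even unitary.
\end{enumerate}
If a set $X$ contains two sites whose directions are at distance at least $\eta$,
then $\diam X\ge c_\eta\max_{x\in X}|x|$. By \eqref{eq:interaction}, the terms
supported on such sets have summable norms.

\begin{proof}[Proof of Lemma~\ref{lem:LGA}]
(a) The cutting scheme is that of \cite{HHKL21}, applied to cones. Divide the
sites into slabs according to the value of $x_1/|x|$, using intervals of length
$\eta$. Let $\Phi'$ consist of the terms that lie in a single slab. Then $\alpha'$
is a product of automorphisms of the slabs, and every term generating $\alpha''$
meets two slabs. Now shift the intervals by $\eta/2$. If one of these terms also
meets two shifted slabs, it contains two directions at distance at least
$\eta/2$. All such terms may be deleted. So, up to an inner automorphism,
$\alpha$ is a product of two layers of LGAs, each supported in a slab. Repeat the
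construction inside each slab, for $x_2/|x|,\dots,x_d/|x|$ in turn. This gives
$2^d$ layers of gates of width at most $\sqrt d\,\eta$. Finally take $\eta$ small.

(b) Let $\Phi'$ consist of the terms in the cone over $U$, and write
$\alpha=\alpha''\circ\alpha'$. Let $U_0\subseteq U$ be compact, and let
$U_1\subseteq U$ be a compact neighborhood of $U_0$. By (a), up to an inner
automorphism, $\alpha'$ maps the algebra of $U_0$ into that of $U_1$. Every term
generating $\alpha''$ contains a site outside the cone over $U$. So those that
also meet the cone over $U_1$ may be deleted, and the remaining ones act
trivially on the algebra of $U_1$.
\end{proof}

\end{document}
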